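\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Blow-up in a compressible gas]{Blow-up in a compressible gas:
the excess volume and the Riemann invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth solutions of the Euler equations for a polytropic gas are studied
with no assumption on their size, symmetry, or vorticity. In dimensions
$d\le3$ it is shown that \emph{every} rapidly decaying disturbance of a gas
at rest with $\int(p^{1/\gamma}-\bar p^{1/\gamma})\,dx\ge0$ is either static
or blows up in finite time. This removes all the other hypotheses from the
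large data theorem of Sideris. It is also shown that two constant states
with the same entropy can be joined by a global smooth flow in a periodic
channel if and only if their Riemann problem has no shock.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in gas dynamics is to decide which smooth initial data
produce a singularity in the Euler equations
\begin{equation}\label{E}
\begin{split}
&\partial_t\rho+\dv(\rho u)=0,\\
&\rho(\partial_tu+u\cdot\nabla u)+\nabla p=0,\\
&\partial_tp+u\cdot\nabla p+\gamma p\dv u=0,\qquad \gamma>1.
\end{split}
\end{equation}
For isentropic flow in one dimension the answer is known from the work of
Lax \cite{Lax} and Chen, Pan and Zhu \cite{CPZ}: the solution is global
exactly when the data contain no compression. In several dimensions shocks
have been described in detail for small data and for data close to special
waves, see Alinhac \cite{Al}, Christodoulou and Miao \cite{CM}, Luk and Speck
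\cite{LuS}, and Buckmaster, Shkoller and Vicol \cite{BSV}. Implosions were
constructed in \cite{MRRS}. These works follow the solution up to the
singularity, which cannot at present be done for general large data.

The classical results for large data are two theorems of Sideris \cite{S}
on compactly supported disturbances of a state $(\bar\rho,0,\bar p)$. The
first assumes that the excess mass is nonnegative, that the \emph{excess
volume}
\begin{equation}\label{eta}
\eta=\int\big((p/\bar p)^{1/\gamma}-1\big)\,dx
\end{equation}
is nonnegative, and that the gas moves outward at supersonic speed on
average. The second needs no large speed. Instead it assumes that the
entropy is at least the ambient one and that the disturbance is compressed
and outgoing near the edge of its support. Later versions, such as
\cite{R,LS}, also ask for compact support and for a sign of a weighted
average that favors the edge.

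In this article we show that the sign of $\eta$ alone is enough. The main
results are as follows. In (a)--(c) the dimension is $d\le3$ and the
disturbance belongs to the Schwartz class.

\begin{itemize}
\item[(a)] Every solution with $\eta\ge0$ blows up in finite time, unless
$u\equiv0$ and $p\equiv\bar p$. The entropy is arbitrary.

\item[(b)] If $\gamma\le1+2/d$ and the entropy is at least the ambient one,
then every solution with positive excess energy blows up in finite time.
This is sharp for a monatomic gas in dimensions $2$ and $3$.

\item[(c)] The data that blow up contain an open dense subset of the
Schwartz class.

\item[(d)] Two states with the same entropy are the end states of a global
$C^1$ solution on $\R\times\T^{d-1}$, $d\ge1$, if and only if neither Riemann
invariant decreases from the left state to the right state. The two sides
of a planar shock are never the end states of such a solution.
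\end{itemize}

For example, by (a) any nonzero Schwartz velocity field, placed in a gas of
uniform pressure, leads to a singularity at every Mach number.

We first prove that in a global solution a certain linear quantity is
nonpositive on every half-space at every time. We then exhibit an average
of these quantities which the conserved energy forces to grow without
bound. The use of convexity along planes moving with the speed of sound
goes back to Sideris \cite{S} and, for wave equations, to John \cite{J}. The
estimate ahead of the wave follows the method of John and Klainerman
\cite{JK}, with the Sobolev inequality of Klainerman and Sideris \cite{KS}.
For (d) we average along rays, as in Chen and Frid \cite{CF}. The
ingredients that we believe to be new are the identity \eqref{key}, which
allows any entropy, its use with the logarithmic multiplier \eqref{mult},
and the inequality \eqref{Phi} for a Riemann invariant of the averaged flow.

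\subsection*{Organization of the paper}
In section 2 we introduce the variables and derive the basic identity. In
section 3 we recall what is known about existence and blow-up. In sections
4 and 5 we prove (a)--(c), and in section 6 we prove (d). In section 7 we
discuss the sharpness of the results and what they leave open.

\section{Conservation laws near a state of rest}\label{s:laws}

\subsection{Volume and energy}
We choose units in which $\bar\rho=1$ and $\bar p=1/\gamma$, so that the
ambient speed of sound is $1$. Throughout the paper $\rho>0$ and $p>0$. Let
\[
n=(\gamma p)^{1/\gamma},\qquad \theta=\rho/n .
\]
Thus $n\,dx$ is the volume that a parcel would fill after being brought
adiabatically to the ambient pressure. For a $C^1$ solution of \eqref{E},
\begin{equation}\label{n}
\partial_tn+\dv(nu)=0,\qquad \partial_t\theta+u\cdot\nabla\theta=0 .
\end{equation}
Hence $\Theta=\sup\theta\ge1$ does not depend on time. Since $\theta$ is a
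decreasing function of the entropy, $\Theta=1$ means that the entropy is
nowhere below the ambient one. We write
\[
p-\bar p=(n-1)+N,\qquad N=\frac{n^\gamma-1}{\gamma}-(n-1)\ge0 .
\]
For rapidly decaying disturbances the quantities
\[
\eta=\int(n-1)\,dx,\qquad
E=\int\Big(\frac12\rho|u|^2+\frac{N}{\gamma-1}\Big)dx
\]
are conserved. The excess energy is
\begin{equation}\label{excess}
\mathcal E=\int\Big(\frac12\rho|u|^2+\frac{p-\bar p}{\gamma-1}\Big)dx
=E+\frac{\eta}{\gamma-1}.
\end{equation}
We call a solution \emph{static} if $E=0$, that is, if $u\equiv0$ and
$p\equiv\bar p$.

\subsection{The basic identity}
Define
\[
a=n-1-|\rho-n|,\quad k=(a+1)u_1,\quad j=\rho u_1,\quad
\Pi=\rho u_1^2+p-\bar p .
\]
The function $a+1=n(1-|\theta-1|)$ is locally Lipschitz, and by \eqref{n} it
satisfies the continuity equation. Therefore, for locally Lipschitz
functions $\alpha,\beta$ of $(t,x_1)$, we have almost everywhere
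\begin{multline}\label{balance}
\partial_t(a\alpha+j\beta)
+\dv\big(\alpha(a+1)u+\beta(ju+(p-\bar p)e_1)\big)\\
=a\,\partial_t\alpha+k\,\partial_1\alpha+j\,\partial_t\beta+\Pi\,\partial_1\beta .
\end{multline}

\begin{lem}\label{l:key}
For every $\xi\in\R$,
\begin{equation}\label{key}
\Pi+\xi(k-j)-\xi^2a=(1-\xi^2)(n-1)+Q(\xi),
\end{equation}
where
\[
Q(\xi)=\min(\rho,n)\,u_1^2+N+(\rho-n)_+(u_1-\xi)^2+(n-\rho)_+\,\xi^2\ge0 .
\]
Moreover, there is $C=C(\gamma,\Theta)$ such that
\begin{equation}\label{drift}
Q(1)-\delta(a+j)\ge-C\delta^2,\qquad 0\le\delta\le1 .
\end{equation}
\end{lem}

\begin{proof}
If $\rho\ge n$, then $k-j=-2(\rho-n)u_1$ and $a=(n-1)-(\rho-n)$. If
$\rho\le n$, then $k=j$ and $a=(n-1)-(n-\rho)$. Since
$\Pi=\rho u_1^2+N+(n-1)$, we obtain \eqref{key} in both cases.

Next,
\[
a+j=(n-1)+\min(\rho,n)\,u_1+(\rho-n)_+(u_1-1)-(n-\rho)_+ .
\]
Completing the two squares and using $\rho\le\Theta n$, we get
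\[
Q(1)-\delta(a+j)\ge N-\delta(n-1)-\tfrac14\delta^2\rho
\ge N-\delta'(n-1)-\tfrac14\Theta\delta^2,
\]
where $\delta'=\delta+\Theta\delta^2/4$. Finally,
\[
\sup_{n>0}\big(\delta'(n-1)-N\big)
=\frac{\gamma-1}{\gamma}\Big((1+\delta')^{\frac\gamma{\gamma-1}}-1\Big)-\delta'
\le C\delta^2 . \qedhere
\]
\end{proof}

\section{Local existence and blow-up}

Let $W=(\log n,\,u,\,\log\theta)$, let $c^2=\gamma p/\rho$, and let
$D=\partial_t+u\cdot\nabla$. Then \eqref{E} takes the form
\begin{equation}\label{sym}
D\log n+\dv u=0,\qquad Du+c^2\nabla\log n=0,\qquad D\log\theta=0 .
\end{equation}
This system is symmetrized by $A=\operatorname{diag}(1,c^{-2}I,1)$, and the
state of rest is $W=0$. We recall the standard local theory, see Majda
\cite[Chapter 2]{M}. Here $\mathcal S$ is the Schwartz class on $\R^d$.

\begin{thm}\label{t:local}
For every $W_0\in\mathcal S$ there is a unique maximal solution
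$W\in C^1([0,T_*);\mathcal S)$ of \eqref{sym} with $W(0)=W_0$. If
$T_*<\infty$, then $\|W(t)\|_{C^1}$ is unbounded as $t\to T_*$.
\end{thm}

The theorem is usually stated in $H^s$ for all large $s$. The decay follows
by energy estimates with polynomial weights, because $W$ solves a linear
symmetric system whose coefficients have bounded derivatives on compact
time intervals.

\begin{defn}
The solution in Theorem~\ref{t:local} is called \emph{global} if
$T_*=\infty$. Otherwise we say that it \emph{blows up in finite time}.
\end{defn}

For comparison we state the large data theorem of \cite{S} in our units. It
is not used below.

\begin{thm}[Sideris]\label{t:sideris}
Let $d=3$, and let $W_0$ be supported in $|x|\le R$. Assume that
\[
\eta\ge0,\qquad \int(\rho_0-1)\,dx\ge0,\qquad
\int\rho_0u_0\cdot x\,dx\ge\frac{16\pi}{3}R^4\max\rho_0 .
\]
Then the solution blows up in finite time.
\end{thm}

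In section~\ref{s:blow} we prove that for nonstatic data only the first of
these inequalities is needed, and that the support need not be compact.

\section{Behaviour of global solutions}

In this section and the next one $d\le3$.

\subsection{The flow ahead of the wave}
For $R\ge1$ put $\phi(t)=(R+t)^{-(d-1)/2}$, and define $T_R$ by
\[
\int_0^{T_R}\phi(t)\,dt=R^6 .
\]
This is possible precisely because $d\le3$. Note that $T_R\ge R^6$ and that
$T_R$ increases with $R$.

\begin{lem}\label{l:ext}
Let $W$ be a global solution. Then, for all sufficiently large $R$,
\begin{equation}\label{ext}
|W(t,x)|\le R^{-20}|x|^{-(d-1)/2}
\qquad\text{for } 0\le t\le T_R,\quad |x|\ge t+2R .
\end{equation}
\end{lem}

\begin{proof}
Let $Z$ stand for the spatial derivatives and the generators of rotations,
the latter acting on $u$ as Lie derivatives. Put
\[
\Omega_t=\Big\{|x|\ge R+t+R^{-6}\int_0^t\phi\Big\},\qquad
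\mathcal H(t)=\sum_{|I|\le10}\int_{\Omega_t}|Z^IW|^2\,dx .
\]
Since $W_0\in\mathcal S$, we have $\mathcal H(0)\le R^{-51}$ for large $R$.
The inequality
\[
r^{d-1}\int_{S^{d-1}}|f(r\omega)|^2\,d\omega
\le2\int_{|x|\ge r}|f|\,|\nabla f|\,dx
\]
and the embedding $H^2(S^{d-1})\subset L^\infty$ give
\begin{equation}\label{sob}
|Z^IW|\le C|x|^{-(d-1)/2}\mathcal H^{1/2}\le C\phi\,\mathcal H^{1/2}
\qquad\text{on }\Omega_t,\quad |I|\le7 .
\end{equation}

Suppose that $\mathcal H\le R^{-50}$ on $[0,t_1]$, where $t_1\le T_R$. The
system \eqref{sym} is invariant under translations and rotations. Hence
$V=Z^IW=(V_0,V',V'')$ satisfies
\[
(DV_0+\dv V',\ DV'+c^2\nabla V_0,\ DV'')=F_I .
\]
Here $F_I$ is a sum of products of at least two factors $Z^JW$, with
coefficients that are smooth functions of $W$. Each factor has order at
most $10$, and the sum of the orders is at most $11$. So all factors but one
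can be estimated by \eqref{sob}, and
$\|F_I\|_{L^2(\Omega_t)}\le C\phi\mathcal H$. Moreover,
\[
\partial_t(AV\cdot V)+\dv\big(u\,AV\cdot V+2V_0V'\big)
=2AV\cdot F_I+(DA+A\dv u)V\cdot V .
\]
The flux is at most $(|u|+c)\,AV\cdot V$ in absolute value. By \eqref{sob},
\[
|u|+c\le1+CR^{-25}\phi\le1+R^{-6}\phi ,
\]
which is the speed of $\partial\Omega_t$. So the boundary term has the
favorable sign, and Gronwall's inequality yields
\[
\mathcal H(t_1)\le C\mathcal H(0)\exp\big(CR^{-25}R^6\big)\le\tfrac12R^{-50}
\]
for large $R$. By continuity, $\mathcal H\le R^{-50}$ on $[0,T_R]$. For these
times $\Omega_t$ contains the set $|x|\ge t+2R$, so \eqref{sob} implies
\eqref{ext}.
\end{proof}

We will use two consequences. For $\sigma\ge1$,
\begin{equation}\label{cap}
\big|\{|x|\le t+\sigma,\ x_1\ge t-\sigma\}\big|
\le C\sigma^2(t+\sigma)^{(d-1)/2}.
\end{equation}
Indeed, this set has width $2\sigma$ and transverse radius at most
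$2\sqrt{\sigma(t+\sigma)}$. Now apply \eqref{ext} with $R,2R,4R,\dots$ in
place of $R$ and sum over the dyadic values of $|x|-t$. We obtain
\begin{equation}\label{tail1}
\int_{|x|\ge t+2R,\ x_1\ge t-R}|W|\,dx\le CR^{-18},\qquad 0\le t\le T_R .
\end{equation}
In the same way, for any fixed $L>1$ and all large $R$,
\begin{equation}\label{tail2}
\int_{|x|\ge t+2R}|W|\,dx\le C_LR^{-17},\qquad 0\le t\le4LR .
\end{equation}

\subsection{An inequality on half-spaces}

\begin{thm}\label{t:half}
Let $W$ be a global solution. Let $\psi$ be a bounded nondecreasing
Lipschitz function on $\R$ that vanishes near $-\infty$. Then, for every
$t_0\ge0$ and every unit vector $\omega$,
\begin{equation}\label{half}
\int(a+\rho u\cdot\omega)(t_0,x)\,\psi(x\cdot\omega)\,dx\le0 .
\end{equation}
\end{thm}

\begin{proof}
We may assume that $\omega=e_1$. We let the weight travel slightly faster
than sound until it has left the wave behind. For large $R$ put
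\[
h(t)=3R\int_{t_0}^t\phi\Big/\int_{t_0}^{T_R}\phi,
\qquad t_0\le t\le T_R ,
\]
so that $0\le h'\le6R^{-5}\phi\le1$. Let
\[
F(t)=\int(a+j)\,\psi\big(x_1-(t-t_0)-h(t)\big)\,dx .
\]
If $R$ is large, the weight is supported in $x_1\ge t-R+h(t)$. By
\eqref{balance} and by \eqref{key} with $\xi=1$,
\[
F'(t)=\int\big(Q(1)-h'(a+j)\big)\,\psi'\,dx .
\]
On the set $|x|\le t+2R$ we use \eqref{drift} and \eqref{cap}. On its
complement we use $Q(1)\ge0$ and \eqref{tail1}. This gives
\[
F'(t)\ge-CR^2\,\frac{h'^2}{\phi}-CR^{-18}h'
\ge-CR^{-8}\phi-CR^{-18}h' ,
\]
with $C$ independent of $R$. Hence $F(t_0)\le F(T_R)+CR^{-2}$. At time $T_R$
the weight is supported in $x_1\ge T_R+2R$, so $F(T_R)\le CR^{-18}$ by
\eqref{tail1}. Since $F(t_0)$ does not depend on $R$, we conclude that
$F(t_0)\le0$.
\end{proof}

\section{Blow-up in finite time}\label{s:blow}

We now show that \eqref{half} cannot persist if the excess volume is not
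sufficiently negative. Put
\[
\kappa=\min\Big(\gamma-1,\ \frac{2}{d\,\Theta}\Big)>0 .
\]

\begin{thm}\label{t:main}
Let $d\le3$, $\gamma>1$, and $W_0\in\mathcal S$. If
\[
\eta+\kappa E>0,
\]
then the solution of \eqref{E} blows up in finite time.
\end{thm}

\begin{proof}
Suppose that the solution is global. Fix $L>1$ and let $R$ be large. For
$0\le t\le t_1=4(L-1)R$ put
\[
\tau=t+4R,\qquad \xi=x_1/\tau .
\]
Below, $o(1)$ denotes a quantity that tends to zero as $R\to\infty$,
uniformly in $t\in[0,t_1]$, with $L$ fixed. Let
\begin{equation}\label{mult}
\ell(\xi)=\log\frac2{1-\xi},\qquad
\alpha=\ell(\xi)+\ell(-\xi),\qquad \beta=\ell(\xi)-\ell(-\xi).
\end{equation}
Let $\chi=\chi_0((|x|-t)/R)$, where $\chi_0$ is smooth, $0\le\chi_0\le1$,
$\chi_0=1$ on $(-\infty,2]$, and $\chi_0=0$ on $[3,\infty)$. On the support
of $\chi$ we have $|\xi|\le1-1/(4L)$. Consider
\[
J_1(t)=\int\chi\,(a\alpha+j\beta)\,dx
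=\int\chi\,\big((a+j)\,\ell(\xi)+(a-j)\,\ell(-\xi)\big)\,dx .
\]

The function $\ell$ increases on $[-1,1-1/(4L)]$ and vanishes at $-1$. Extend
it by constants outside this interval. By \eqref{tail2} the cutoff can then
be dropped at the cost of $o(1)$. So Theorem~\ref{t:half} with
$\omega=\pm e_1$ gives
\begin{equation}\label{upper}
J_1(t_1)\le o(1).
\end{equation}
By dominated convergence,
\begin{equation}\label{start}
J_1(0)=\log4\int a(0,x)\,dx+o(1).
\end{equation}

Next, $\beta'(\xi)=2/(1-\xi^2)$ and $\alpha'(\xi)=\xi\beta'(\xi)$. Also
$\partial_t\xi=-\xi/\tau$ and $\partial_1\xi=1/\tau$. Therefore, by
\eqref{key}, the right hand side of \eqref{balance} equals
\[
\frac{\beta'(\xi)}{\tau}\big(\Pi+\xi(k-j)-\xi^2a\big)
=\frac2\tau\Big(n-1+\frac{Q(\xi)}{1-\xi^2}\Big).
\]
The derivatives of $\chi$ are bounded by $C_L/\tau$ and are supported in
$|x|\ge t+2R$. Using \eqref{tail2} again, we obtain
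\[
\tau J_1'(t)\ge2\eta+2\int\big(\min(\rho,n)\,u_1^2+N\big)\,dx-o(1).
\]
Define $J_2,\dots,J_d$ in the same way with the other coordinates, and let
$J$ be the mean of $J_1,\dots,J_d$. Since $\min(\rho,n)\ge\rho/\Theta$,
\[
\tau J'(t)\ge2\eta+2\int\Big(\frac{\rho|u|^2}{d\,\Theta}+N\Big)dx-o(1)
\ge2(\eta+\kappa E)-o(1).
\]
On $[0,t_1]$ the variable $\tau$ increases by the factor $L$. We integrate,
use \eqref{upper} and \eqref{start}, and let $R\to\infty$. The result is
\[
\log4\int a(0,x)\,dx+2(\eta+\kappa E)\log L\le0 .
\]
This is false for large $L$.
\end{proof}

\begin{cor}\label{c:eta}
Every solution with $\eta\ge0$ is static or blows up in finite time.
\end{cor}

\begin{proof}
If the solution is not static, then $E>0$.
\end{proof}

\begin{cor}\label{c:energy}
Let $\gamma\le1+2/(d\Theta)$. Then every solution with $\mathcal E>0$ blows
up in finite time.
\end{cor}

\begin{proof}
In this case $\kappa=\gamma-1$, so
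$\eta+\kappa E=(\gamma-1)\mathcal E$ by \eqref{excess}.
\end{proof}

\begin{cor}\label{c:generic}
There is an open dense subset of $\mathcal S$ all of whose elements blow up
in finite time.
\end{cor}

\begin{proof}
Take the set of data for which \eqref{half} fails at $t_0=0$ for some $\psi$
and $\omega$. It is open, and it consists of data that blow up. To see that
it is dense, it suffices to approximate a datum supported in a ball
$|x|\le M$. Add to $\log n$ a small nonnegative bump supported in
$x_1>M+1$, leaving $u$ and $\theta$ unchanged. Then $a+j=n-1\ge0$ for
$x_1>M$, and \eqref{half} fails for $\psi(s)=\min\{1,(s-M)_+\}$ and
$\omega=e_1$.
\end{proof}

\section{Flows with two end states}

We now consider \eqref{E} in the channel $\R\times\T^{d-1}$, with any
$d\ge1$. We say that a $C^1$ solution has the end states $U_L$, $U_R$ if, for
some $R$, its initial value is the constant $U_L$ for $x_1\le-R$ and the
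constant $U_R$ for $x_1\ge R$. In between the data are arbitrary. Let
$u_L,u_R$ be the first components of the velocity in these states, let
$c_L,c_R$ be the sound speeds, and put
\[
\lambda_L=u_L-c_L,\qquad \lambda_R=u_R+c_R .
\]
A $C^1$ disturbance cannot enter a constant state faster than sound, see
\cite{S0,S}. Thus the solution equals
\begin{equation}\label{speed}
U_L\ \text{ for } x_1\le-R+\lambda_Lt,\qquad
U_R\ \text{ for } x_1\ge R+\lambda_Rt .
\end{equation}

\begin{thm}\label{t:riemann}
Let $U_L$ and $U_R$ have the same entropy. There is a global $C^1$ solution
with these end states if and only if
\begin{equation}\label{rare}
u_R-u_L\ge\frac{2}{\gamma-1}\,|c_R-c_L| .
\end{equation}
\end{thm}

Condition \eqref{rare} says that neither of the Riemann invariants
$u_1\pm2c/(\gamma-1)$ decreases from $U_L$ to $U_R$. Equivalently, the
solution of the one-dimensional Riemann problem contains no shock.

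\begin{proof}
We choose units in which $\rho=n$ in both end states, and we write
$P(r)=r^\gamma/\gamma$ and $c(r)=r^{(\gamma-1)/2}$.

Assume \eqref{rare}. Interpolate $(u,c)$ linearly between the end states,
using a smooth monotone function of $x_1$ as the parameter. This gives
one-dimensional isentropic data with nondecreasing Riemann invariants. Such
data, with density bounded above and below, have a global $C^1$ solution
with positive density \cite{Lax,CPZ}. The transverse velocity is simply
transported.

Conversely, suppose that there is a global $C^1$ solution. Let $\bar f$ be
the mean of $f$ over $\T^{d-1}$, and put
\[
\langle f\rangle_T(\xi)=\frac1{\log T}\int_T^{T^2}\bar f(t,t\xi)\,\frac{dt}t .
\]
By \eqref{speed}, the mass and the energy in a slab $|x_1|\le Mt$ are $O(t)$.
Hence the transverse means of $\rho$, $\rho u_1$, $\rho u_1^2$ and $p$ at
$(t,t\xi)$ are bounded in $L^1_{\rm loc}(d\xi)$, uniformly for $t\ge1$. Along
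a sequence $T\to\infty$ we therefore have, in the sense of measures,
\[
\langle\rho\rangle_T\to\varrho,\qquad
\langle\rho u_1\rangle_T\to m,\qquad
\langle\rho u_1^2+p\rangle_T\to\sigma .
\]
The integral of $|\rho-n|$ over the channel is finite and conserved, so also
$\langle n\rangle_T\to\varrho$. Since $p=P(n)$, it follows that
$\varrho\in L^\gamma_{\rm loc}$.

For $\varphi\in C_c^\infty(\R)$ the continuity equation gives
\[
t\frac d{dt}\int\bar\rho(t,t\xi)\,\varphi\,d\xi
=\int\big(\overline{\rho u_1}\,\varphi'-\bar\rho\,(\xi\varphi)'\big)\,d\xi .
\]
The integral on the left is bounded in $t$. After averaging we get
$m'=\xi\varrho'$. In the same way the momentum equation gives
$\sigma'=\xi m'$. Put
\[
z=\xi\varrho-m,\qquad H=\sigma-2\xi m+\xi^2\varrho .
\]
Then
\begin{equation}\label{zH}
z'=\varrho,\qquad H'=2z .
\end{equation}
In particular $z$ is locally absolutely continuous and $H\in C^1$. By
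\eqref{speed} and continuity,
\begin{equation}\label{ends}
\begin{aligned}
z(\lambda_R)&=\rho_Rc_R, & H(\lambda_R)&=\rho_Rc_R^2+P(\rho_R),\\
z(\lambda_L)&=-\rho_Lc_L, & H(\lambda_L)&=\rho_Lc_L^2+P(\rho_L).
\end{aligned}
\end{equation}
Since $z$ is nondecreasing, this shows that $\lambda_L<\lambda_R$.

For all $v\in\R$ and $r>0$, convexity gives
\[
\rho(\xi-u_1)^2+P(n)\ge2v\rho(\xi-u_1)-v^2\rho+P(r)+P'(r)(n-r).
\]
This inequality survives averaging and the passage to the limit. Taking the
supremum over rational $v$ and $r$, we obtain almost everywhere
\begin{equation}\label{convex}
H\ge z^2/\varrho+P(\varrho).
\end{equation}
Where $\varrho=0$, this means that $z=0$ and $H\ge0$. By continuity,
$H\ge\inf_{r>0}(z^2/r+P(r))$ everywhere.

Fix $\epsilon>0$, and let $r(\xi)$ be the largest root of
\begin{equation}\label{root}
z^2/r+P(r)=H+\epsilon .
\end{equation}
Put $v=z/r$ and $c=c(r)$. The left hand side of \eqref{root} is strictly
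convex in $r$, and its infimum is less than $H+\epsilon$. Hence its
derivative $c^2-v^2$ is positive at the root. So $r$ is locally absolutely
continuous and $|v|<c$. By \eqref{convex}, $\varrho\le r$ almost everywhere.
Differentiating \eqref{root} and using \eqref{zH}, we find
\[
(c^2-v^2)\,r'=2v(r-\varrho).
\]
Consequently,
\begin{equation}\label{Phi}
\Big(v+\frac{2c}{\gamma-1}\Big)'
=\frac\varrho r+(c-v)\frac{r'}r
=\frac\varrho r+\frac{2v}{c+v}\Big(1-\frac\varrho r\Big)\le1 .
\end{equation}
We integrate this from $\lambda_L$ to $\lambda_R$ and let $\epsilon\to0$. By
\eqref{ends}, at the two end points $H$ is the minimum of $z^2/r+P(r)$, and
it is attained at $\rho_L$ and $\rho_R$ respectively. Thus $(v,c)$ tends to
$(-c_L,c_L)$ at $\lambda_L$ and to $(c_R,c_R)$ at $\lambda_R$. We obtain
\[
c_R+c_L+\frac{2(c_R-c_L)}{\gamma-1}\le\lambda_R-\lambda_L
=u_R-u_L+c_R+c_L .
\]
This is one half of \eqref{rare}. The other half follows by the reflection
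$x_1\to-x_1$.
\end{proof}

The two sides of a shock have different entropies, so they need a separate
argument.

\begin{thm}\label{t:shock}
If $U_L$ and $U_R$ are joined by an admissible planar shock, then there is no
global $C^1$ solution with these end states.
\end{thm}

\begin{proof}
After a reflection, a Galilean transformation and a change of units, $U_R$ is
the state of rest and lies ahead of the shock. The density and the entropy
increase across the shock. Hence $n_L\ge\rho_L>1$ and $u_L>0$, and in the
state $U_L$ we have
\[
a+j=\rho_L-1+\rho_Lu_L>0 .
\]
Suppose that the solution is global. Let $\psi(s)=\min\{1,(s+M)_+\}$ and
\[
F(t)=\int(a+j)\,\psi\big(x_1-(1+\delta)t\big)\,dx,\qquad 0<\delta\le1 .
\]
Fix $M$ so large that $F(0)>0$. By \eqref{balance} and Lemma~\ref{l:key},
$F'\ge-C\delta^2$. By \eqref{speed}, $F$ vanishes at $t=(M+R)/\delta$. Hence
$F(0)\le C(M+R)\delta$, which is false for small $\delta$.
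\end{proof}

\section{Steady vortices and sharpness}

For $d=2,3$ there are nonzero smooth compactly supported solutions of
\[
V\cdot\nabla V+\nabla q=0,\qquad \dv V=0,\qquad V\cdot\nabla q=0 .
\]
In the plane these are circular vortices. In space they were found by
Gavrilov \cite{G}. For small $\epsilon>0$ put
\[
p=\bar p+\epsilon^2q,\qquad \rho=n=(\gamma p)^{1/\gamma},\qquad
u=\epsilon\rho^{-1/2}V .
\]
Then $\dv(\rho u)=0$ and $\rho u\otimes u=\epsilon^2V\otimes V$. So this is a
steady isentropic solution of \eqref{E} which is not static. Testing the
momentum equation with $x$ gives
\begin{equation}\label{virial}
\eta=-\frac1d\int\rho|u|^2\,dx-\int N\,dx .
\end{equation}
Thus global nonstatic solutions exist with $\eta$ negative and arbitrarily
close to zero, and the threshold in Corollary~\ref{c:eta} cannot be lowered.
For a monatomic gas, $\gamma=1+2/d$, the identity \eqref{virial} says that
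$\mathcal E=0$. So the strict inequality in Corollary~\ref{c:energy} is
necessary. Finally, $\int N\,dx=O(\epsilon^4)$, so $\eta/E\to-2/d$ as
$\epsilon\to0$. Hence the constant $\kappa$ in Theorem~\ref{t:main} is optimal
when $\Theta=1$ and $\gamma\ge1+2/d$.

The restriction on the dimension is also necessary. For $d\ge4$ small
compactly supported irrotational isentropic data have global solutions by
the theorem of Klainerman \cite{K}, whatever the sign of $\eta$.

\begin{rem}
Our results do not classify all global solutions. When $\eta+\kappa E\le0$ we
have only the necessary condition \eqref{half}. In particular, we do not
decide whether every nontrivial irrotational isentropic disturbance blows
up, nor do we treat periodic data. For end states with different entropies
we cover only the case of a single shock. The proofs are by contradiction,
and they do not show that the first singularity is a shock.
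\end{rem}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, Blowup of small data solutions for a quasilinear
wave equation in two space dimensions, \emph{Ann. of Math.} \textbf{149}
(1999), 97--127.

\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, Shock formation and
vorticity creation for 3D Euler, \emph{Comm. Pure Appl. Math.} \textbf{76}
(2023).

\bibitem{CPZ} G. Chen, R. Pan and S. Zhu, Singularity formation for the
compressible Euler equations, \emph{SIAM J. Math. Anal.} \textbf{49} (2017),
2591--2614.

\bibitem{CF} G.-Q. Chen and H. Frid, Large-time behavior of entropy
solutions of conservation laws, \emph{J. Differential Equations}
\textbf{152} (1999), 308--357.

\bibitem{CM} D. Christodoulou and S. Miao, \emph{Compressible Flow and
Euler's Equations}, International Press, 2014.

\bibitem{G} A. V. Gavrilov, A steady Euler flow with compact support,
\emph{Geom. Funct. Anal.} \textbf{29} (2019), 190--197.

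\bibitem{J} F. John, Blow-up for quasilinear wave equations in three space
dimensions, \emph{Comm. Pure Appl. Math.} \textbf{34} (1981), 29--51.

\bibitem{JK} F. John and S. Klainerman, Almost global existence to nonlinear
wave equations in three space dimensions, \emph{Comm. Pure Appl. Math.}
\textbf{37} (1984), 443--455.

\bibitem{K} S. Klainerman, Uniform decay estimates and the Lorentz
invariance of the classical wave equation, \emph{Comm. Pure Appl. Math.}
\textbf{38} (1985), 321--332.

\bibitem{KS} S. Klainerman and T. C. Sideris, On almost global existence for
nonrelativistic wave equations in 3D, \emph{Comm. Pure Appl. Math.}
\textbf{49} (1996), 307--321.

\bibitem{LS} N.-A. Lai and N. M. Schiavone, Lifespan estimates for the
compressible Euler equations with damping via Orlicz spaces techniques,
\emph{J. Evol. Equ.} \textbf{23} (2023).

\bibitem{Lax} P. D. Lax, Development of singularities of solutions of
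nonlinear hyperbolic partial differential equations, \emph{J. Math. Phys.}
\textbf{5} (1964), 611--613.

\bibitem{LuS} J. Luk and J. Speck, Shock formation in solutions to the 2D
compressible Euler equations in the presence of non-zero vorticity,
\emph{Invent. Math.} \textbf{214} (2018), 1--169.

\bibitem{M} A. Majda, \emph{Compressible Fluid Flow and Systems of
Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the
implosion of a compressible fluid I, II, \emph{Ann. of Math.} \textbf{196}
(2022).

\bibitem{R} M. A. Rammaha, Formation of singularities in compressible fluids
in two-space dimensions, \emph{Proc. Amer. Math. Soc.} \textbf{107} (1989),
705--714.

\bibitem{S0} T. C. Sideris, Formation of singularities in solutions to
nonlinear hyperbolic equations, \emph{Arch. Rational Mech. Anal.}
\textbf{86} (1984), 369--381.

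\bibitem{S} T. C. Sideris, Formation of singularities in three-dimensional
compressible fluids, \emph{Comm. Math. Phys.} \textbf{101} (1985), 475--485.

\end{thebibliography}
\end{document}
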